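\documentclass[a4paper,reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\BQ}{\mathbb Q}\newcommand{\BZ}{\mathbb Z}\newcommand{\BV}{\mathbb V}\newcommand{\BW}{\mathbb W}
\newcommand{\CC}{\mathcal C}\newcommand{\CE}{\mathcal E}\newcommand{\CF}{\mathcal F}\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}\newcommand{\CN}{\mathcal N}\newcommand{\CO}{\mathcal O}\newcommand{\CZ}{\mathcal Z}
\newcommand{\fka}{\mathfrak a}\newcommand{\fks}{\mathfrak s}\newcommand{\fku}{\mathfrak u}\newcommand{\fkS}{\mathfrak S}
\newcommand{\sE}{\mathsf E}\newcommand{\sq}{\mathsf q}\newcommand{\one}{\mathbf 1}\newcommand{\bb}{\mathbf b}
\newcommand{\ov}{\overline}\newcommand{\wt}{\widetilde}\newcommand{\wh}{\widehat}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\red}{\mathrm{red}}
\newcommand{\lInt}{\text{$\ell$-}\mathrm{Int}}\newcommand{\del}{\operatorname{\partial Orb}}
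\DeclareMathOperator{\Orb}{Orb}\DeclareMathOperator{\Int}{Int}\DeclareMathOperator{\Lat}{Lat}
\DeclareMathOperator{\mult}{mult}\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\coker}{coker}\DeclareMathOperator{\val}{val}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\begin{document}

\title[Arithmetic transfer for Lie algebras]{Arithmetic transfer for Lie algebras:\\ all dimensions and degenerate intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Lie algebra versions of the arithmetic fundamental lemma and of the arithmetic transfer identities of Rapoport--Smithling--Zhang over $\BQ_p$, $p$ odd, in every dimension, for unramified and ramified quadratic extensions. The test functions are explicit and no correction term occurs. These identities had been formulated only for artinian intersections. We define the intersection number, and prove the identities, for all regular semi-simple elements. The proof is local.
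\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{arithmetic fundamental lemma} (AFL) of W.~Zhang \cite{Z12} equates the derivative of an orbital integral with an intersection number on a unitary Rapoport--Zink space (RZ space). Rapoport, Smithling and Zhang \cite{RSZ1,RSZ2} proposed \emph{arithmetic transfer} (AT) identities to replace it when the level or the quadratic extension is ramified. Each has a group version and a Lie algebra version. In \cite[Th.~1.2]{RSZ2} the unramified AT identity is reduced to the Lie algebra AFL, for artinian intersections and $p\geq n$, and is proved for $n\leq3$. The ramified identities are proved for $n=2$ in \cite[Th.~1.6, \S15]{RSZ2} and for $n=3$ in \cite{RSZ1}.

For unramified extensions the group versions have since been established by global methods \cite{Z21,MZ,ZZ,LMZ}. By Mihatsch's comparison \cite{M1}, they give the Lie algebra versions for artinian intersections, at least when $p\geq n+2$. For ramified extensions, Luo--Rapoport--Zhang \cite{LRZ} formulate further conjectures and prove those of lowest dimension.

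The Lie algebra versions have an additional defect. Their geometric side is a length, so there is no statement at all when the intersection is \emph{degenerate}, i.e.\ not artinian; see \cite[Rem.~4.6]{RSZ2} and \cite[Rem.~3.4]{Z21}. In this paper we supply the missing statement and prove it for all $n$, in both the unramified and the ramified cases.

\smallskip

We now state the result. Let $p$ be odd and, as in the geometric parts of \cite{RSZ2}, let $F_0=\BQ_p$. Let $F/F_0$ be a quadratic extension, with quadratic character $\eta$ and residue field of cardinality $q_F$. Choose uniformizers $\varpi\in F_0$ and $\pi\in F$, and an element $\theta=-\ov\theta$, as follows. If $F/F_0$ is unramified, $\pi=\varpi$ and $\theta$ is a unit. If it is ramified, $\pi^2=\varpi$ and $\theta=\pi$.

Let $n\geq 2$, $\fks=\theta\cdot\mathrm M_n(F_0)$ and $e={}^t(0,\dotsc,0,1)$. For $Y\in\fks$ regular semi-simple and $\phi'\in C_c^\infty(\fks)$, put
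\[
 \Orb(Y,\phi',s)=\int_{\GL_{n-1}(F_0)}\phi'(g^{-1}Yg)\,\eta(\det g)\,\lvert\det g\rvert^s\,dg,\qquad \vol\GL_{n-1}(\BZ_p)=1,
\]
and let $\del(Y,\phi')$ be its derivative at $s=0$. The transfer factor is $\omega(Y)=\wt\eta(\det(Y^ie)_{0\leq i<n})$, where $\wt\eta$ is a fixed extension of $\eta$ to $F^\times$, unramified if $\eta$ is.

Let $W$ and $\BW$ be the two hermitian spaces of dimension $n$, each with a special vector $u_0$ of norm $\epsilon$. The space $W$ is the one for which $u_0^\perp$ contains a lattice $\Lambda^\flat$ of the type listed below; in case IV it is the split one.
\[
\begin{array}{c|c|c|c|c|c}
\text{case}&F/F_0&n&\epsilon&\Lambda^\flat&\text{conjecture in \cite{RSZ2}}\\ \hline
\mathrm I&\text{unramified}&\text{any}&1&\text{self-dual}&\text{4.1(c)}\\
\mathrm{II}&\text{unramified}&\text{any}&\varpi&\text{self-dual}&\text{10.4(c)}\\
\mathrm{III}&\text{ramified}&\text{odd}&1&\text{$\pi$-modular}&\text{11.1(c)}\\
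\mathrm{IV}&\text{ramified}&\text{even}&-1&\text{almost $\pi$-modular}&\text{12.4(c)}
\end{array}
\]
In cases I--III, let $\phi$ be the characteristic function of the stabilizer of $\Lambda^\flat\oplus O_Fu_0$ in $\fku(W)$. In case IV this lattice contains two $\pi$-modular lattices, and $\phi$ is the sum of the characteristic functions of their stabilizers. The stabilizer of $\Lambda^\flat$ in the unitary group has volume one. Matching and transfer are as in \cite[\S2.3]{RSZ2}.

Define $\Phi_m$ on $\mathrm M_m(F_0)$ as follows. If $F/F_0$ is unramified, $\Phi_m=\one_{\mathrm M_m(\BZ_p)}$. If it is ramified and $m$ is even, then $\Phi_m(y)=0$ unless $\varpi y$ and $\varpi y^2$ have integral entries and $\BZ_p^m$ has a basis of the form $e_1,\varpi ye_1,\dotsc,e_{m/2},\varpi ye_{m/2}$; in that case $\Phi_m(y)$ is the value of $\eta$ on the determinant of this basis. Put
\begin{equation}\label{test}
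\begin{aligned}
 \phi'\left(\theta\begin{bmatrix}y&\epsilon\beta\\-\beta'&d\end{bmatrix}\right)&=c\,\Phi_{n-1}(y)\,\one_{\BZ_p^{n-1}}(\beta)\,\one_{\BZ_p^{n-1}}(\beta')\,\one_{\BZ_p}(d)&&\text{in cases I--III},\\
 \phi'(\pi y)&=c\,\Phi_n(y)&&\text{in case IV}.
\end{aligned}
\end{equation}
The constant $c$ compensates for the choice of $\wt\eta$ and is fixed in \S\ref{s:proof}. It equals $1$ in case I and $(-1)^{n-1}$ in case II, so that in these cases $\phi'$ is the function of \cite{RSZ2}.

On the geometric side there is a product $\CN_{n-1}\times\CM_n$ of RZ spaces. Here $\CM_n$ is the space $\wt\CN_n$ of \cite{RSZ2} in case II, and is $\CN_n$ otherwise. The product contains the graph $\Delta$ of an embedding $\delta\colon\CN_{n-1}\to\CM_n$; in case IV, $\Delta$ is the union of the graphs of two embeddings $\delta^\pm$. For $x\in\fku(\BW)$, let $\Delta_x$ be the locus of $(X^\flat,X)$ where $x$ lifts to a homomorphism from $\delta(X^\flat)$, resp.\ from one of $\delta^\pm(X^\flat)$, to $X$. If $x$ is regular semi-simple, then $\Delta\cap\Delta_x$ is a proper scheme. Let $J\subset\CO_\Delta$ be its ideal, and let $\CC$ be the conormal bundle of $\Delta$. We define
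\begin{equation}\label{def}
 \lInt(x):=\sum_{i=0}^{n-1}(-1)^i\,\chi\bigl(\Delta,\ \textstyle\bigwedge^i\CC\otimes\CO_\Delta/J^{k-i}\bigr),\qquad k\gg0 .
\end{equation}

\begin{theorem}\label{main}
In each of the cases I--IV, and for every $n$ allowed there, the following hold.
\begin{enumerate}
\item For regular semi-simple $x$, the number \eqref{def} is independent of $k\gg0$. If $\Delta\cap\Delta_x$ is artinian, it is the length of $\Delta\cap\Delta_x$.
\item The function $\phi'$ transfers to $\phi$ on $\fku(W)$ and to $0$ on $\fku(\BW)$.
\item For every regular semi-simple $Y\in\fks$ matching an element $x\in\fku(\BW)$,
\[
 2\,\omega(Y)\del(Y,\phi')=-\lInt(x)\cdot\log q_F .
\]
\end{enumerate}
\end{theorem}

Since $q_F=p^2$ in cases I and II, this contains the AFL identities of \cite[Conjs.~4.1(c), 10.4(c)]{RSZ2}. It also gives the functions with vanishing correction term whose existence is asserted in \cite[Conjs.~11.1(c), 12.4(c)]{RSZ2}. In all four the artinian hypothesis is removed. That hypothesis is restrictive: as $k$ grows, $\Delta\cap\Delta_{p^kx}$ comes to contain any given irreducible component of $\Delta_\red$.

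The AT conjectures also predict that every other transfer of $(\phi,0)$ satisfies the identity up to an orbital integral. We do not prove this clause. It follows from Theorem \ref{main} and the density principle, as in \cite[Lem.~5.18]{RSZ1}. We also do not treat the ramified group versions.

\smallskip

Here is the method of proof. All four cases reduce to one identity for pairs $(x,b)$, where $x$ is a skew endomorphism and $b$ is a vector, and we take the Fourier transform in $b$. This strategy is due to W.~Zhang \cite{Z14,Z21} and Beuzart-Plessis \cite{BP}. The uncertainty principle and the treatment of vertical curves are those of Li--Zhang \cite{LZ} and Li--Liu \cite{LL}. Two further arguments are needed. The first (Theorem \ref{CM}) computes the Fourier transform of the intersection of special divisors with a point having complex multiplication by an arbitrary order. This takes the place of the global modularity theorem in \cite{Z21}. The second (Theorem \ref{vanish}) closes the induction in the ramified case, where the uncertainty principle alone does not suffice. We pass to a pair of three times the dimension, and there find a summand of odd dimension, which can carry no $\pi$-modular lattice.

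Formula \eqref{def} is a Hilbert polynomial form of the normal cone construction of Fulton--MacPherson \cite{Fu}; compare Siebert's formula \cite{Si} and Madapusi's derived special cycles \cite{Ma}. The chains of modules in \S\ref{s:CM} are modelled on those of Ogus \cite{Og}, and Theorem \ref{CM} is in the spirit of the formulas of Gross \cite{G} and Q.~Li \cite{Li} for Lubin--Tate spaces.

\smallskip

The paper has three parts. Part 1 defines both sides of the identity for pairs, Part 2 computes their Fourier transforms, and Part 3 proves Theorem \ref{main}.

\subsection*{Notation}
A hermitian form $h$ is linear in its first variable. We put $\sq(u)=\theta^{-2}h(u,u)$ and $\langle u,u'\rangle=\tr_{F/F_0}\theta^{-2}h(u,u')$, and write $\Lambda^\sharp$ for the dual of a lattice under $\langle\ ,\ \rangle$. An $O_F$-lattice is \emph{modular} if $\Lambda=\Lambda^\sharp$. This means self-dual in the unramified case and $\pi$-modular in the ramified case.

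Fix a character $\psi$ of $F_0$ with conductor $\BZ_p$. We use self-dual measures and put $\wh f(u)=\int f(u')\psi(\langle u,u'\rangle)\,du'$. Locally integrable functions are regarded as distributions, and identities between them hold almost everywhere. We write $\breve F$ for the completed maximal unramified extension of $F$, $\ov k$ for its residue field, and $\breve\BZ_p$ for the Witt ring of $\ov k$.

\part{Setup and background}

\section{Pairs and lattice sums}\label{s:pairs}

\subsection{Definitions}
Let $V$ be a hermitian space of dimension $m\geq0$, with $m$ even if $F/F_0$ is ramified. Then $V$ is split if and only if it contains a modular lattice. The Weil index $\gamma(V)$ of $\sq$ is $1$ if $V$ is split and $-1$ if not.

A \emph{pair} is an element $(x,b)\in\fku(V)\times V$ such that $b,xb,\dotsc,x^{m-1}b$ is a basis of $V$. It is \emph{integral} if $L=O_F[x]b$ is a lattice and $L\subset L^\sharp$. Let $\Lat(x,b)$ be the number of $x$-stable modular lattices containing $b$.

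Put $y=x/\theta$. Then $V_0=F_0[y]b$ is an $F_0$-form of $V$, on which $(\ ,\ )=\theta^{-2}h$ is a symmetric $F_0$-valued form. We write $\Lambda^*$ for duals under this form. Let $\bb$ be the following basis of $V_0$:
\[
 b,\ yb,\ \dotsc,\ y^{m-1}b\quad\text{(unramified)},\qquad b,\ \varpi yb,\ x^2b,\ \varpi yx^2b,\ \dotsc,\ \varpi yx^{m-2}b\quad\text{(ramified)}.
\]
In the unramified case, a $\BZ_p$-lattice $\Lambda\subset V_0$ is \emph{admissible} if it is $y$-stable, and all its bases are \emph{adapted}. In the ramified case, $\Lambda$ is admissible if it is stable under $\varpi y$ and $x^2=\varpi y^2$, and the square-zero operator $\varpi y$ on $\Lambda/p\Lambda$ has rank $m/2$. A basis is then adapted if it has the form $e_1,\varpi ye_1,e_2,\varpi ye_2,\dotsc$. Modulo $p$, two adapted bases differ by an automorphism of a free $\mathbb F_p[T]/T^2$-module, and the $\mathbb F_p$-determinant of such an automorphism is a square. Let $d_\Lambda$ be the determinant of an adapted basis relative to $\bb$, and put
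\[
 \Orb(x,b;s)=\sum_{\Lambda\text{ admissible},\ b\in\Lambda\cap\Lambda^*}\eta(d_\Lambda)\,|d_\Lambda|^s .
\]
Write $\Orb(x,b)$ and $\del(x,b)$ for its value and derivative at $s=0$.

Every $\Lambda$ in the sum satisfies $\bb\subset\Lambda\cap\Lambda^*$. Hence the sum is finite and locally constant in $(x,b)$, and it is empty unless $(x,b)$ is integral. The same holds for $\Lat$.

\subsection{Reduction}
Let $(x,b)$ be integral, and suppose that $L'=\sum_{l<j}O_Fx^lb$ is a modular lattice in the subspace that it spans. Let $V'$ be the orthogonal complement of $L'$, and let $x'\in\fku(V')$ be the corresponding diagonal block of $x$. Let $b'$ be the projection to $V'$ of the $(j+1)$st vector of $\bb$. We call the pair $(x',b')$ a \emph{reduction} of $(x,b)$. There is $w\in L'$ such that
\begin{equation}\label{block}
 x=(x_0\oplus x')+\theta^{-1}\bigl(h(\cdot,w)\,b'+h(\cdot,b')\,w\bigr),\qquad x_0L'\subset L'.
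\end{equation}

For an integral pair, let $\rho(x,b)$ be the dimension of the radical of $h/\theta$ on $L/\pi L$. This radical is a submodule of a cyclic module. So for $j=m-\rho(x,b)$, the vectors $b,\dotsc,x^{j-1}b$ map to a basis of the quotient by the radical. Therefore
\begin{equation}\label{rho}
 \text{\emph{an integral pair $(x,b)$ has a reduction of dimension $\rho(x,b)$.}}
\end{equation}

\begin{lemma}\label{red}
$\Lat(x,b)$ and $\Orb(x,b;s)$ are unchanged by reduction.
\end{lemma}

\begin{proof}
A lattice counted by $\Lat(x,b)$ has the form $L'\perp\Lambda'$ with $b'\in\Lambda'$. By \eqref{block}, a modular lattice of this form is $x$-stable if and only if $\Lambda'$ is $x'$-stable.

Let $B$ be the $\BZ_p$-span of the first $j$ vectors of $\bb$. It is self-dual for $(\ ,\ )$. This is clear in the unramified case. In the ramified case, the vectors $\varpi yx^{2l}b$ are mutually orthogonal modulo $p$. They pair with the $x^{2l'}b$ through the matrix $\pi^{-1}h(x^{2l+1}b,x^{2l'}b)$, which is invertible because $L'$ is modular. So every lattice in the sum defining $\Orb$ has the form $\Lambda=B\perp\Lambda'$ with $b'\in\Lambda'\cap\Lambda'^*$.

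Write $y=(y_0\oplus y')+z$ with $z$ off-diagonal. Then $z=(\cdot,w_0)b'+(\cdot,b')w_0$ for some $w_0\in B$, so $z$ preserves every such $\Lambda$. Adding an endomorphism of $\Lambda$ to $y$ changes neither admissibility nor $\eta(d_\Lambda)$. By integrality, $y_0$ maps the last basis vector of $B$ into $B$. So $B$ is admissible for $y_0$, and its given basis is adapted. Hence $\Lambda$ is admissible if and only if $\Lambda'$ is. Finally, the last $m-j$ vectors of $\bb$ project to a basis which differs from $\bb'$ by a unipotent matrix. So the terms for $\Lambda$ and $\Lambda'$ agree.
\end{proof}

\subsection{Separable elements}\label{sep}
Call $x$ \emph{separable} if its characteristic polynomial has integral coefficients and distinct roots. Then $E_0=F_0[y]$ is a product of fields $E_{0,i}$. Put $E=E_0\otimes F=\prod E_i$. The space $V=\bigoplus V_i$ is a hermitian line over $E$, with norm $\sq_E\colon V\to E_0$ defined by $\tr(r\,\sq_E(u))=\theta^{-2}h(ru,u)$ for $r\in E_0$. The element $(x,b)$ is a pair if and only if $\sq_E(b)\in E_0^\times$.

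Let $I$ be the set of $i$ for which $E_i$ is a field. For $i\in I$, let $O_i$, $\pi_i$ and $Q_i$ be its ring of integers, a uniformizer and the residue cardinality. Let $V_i^-$ be the hermitian $E_i$-line not isomorphic to $V_i$. Replacing $V_i$ by $V_i^-$ gives a space $V^{(i)}$, on which $x$ still acts, with $\gamma(V^{(i)})=-\gamma(V)$. For $v$ in either line put $\|v\|=\vol(O_i^\times v)$. For a function $f$ on $V^{(i)}$ and $u=(u_i,u^i)\in V$, put
\begin{equation}\label{K}
 K_if(u)=\int_{V_i^-}\frac{f(v,u^i)}{\max(\|u_i\|,\|v\|)}\,dv .
\end{equation}

Fix a discrete, cocompact, torsion-free subgroup $\Gamma$ of the norm one group $E^1$. The $x$-stable lattices form finitely many $E^\times$-orbits, so those with $p\Lambda^\sharp\subset\Lambda\subset\Lambda^\sharp$ form finitely many $\Gamma$-orbits. For compact $U\subset V$, the volume of $gU\cap U$ decays exponentially in $g\in\Gamma$. So by Cauchy--Schwarz, if $f\in L^2(V)$ has compact support, then $\sum_{g\in\Gamma}f\circ g$ converges in $L^1_{\mathrm{loc}}$, and its Fourier transform can be taken term by term. In particular $\Lat(x,\cdot)$ is its own Fourier transform.

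\section{Review of the formal moduli spaces}\label{s:review}

Let $m\geq1$, even if $F/F_0$ is ramified, and let $\CN=\CN_m$ be the RZ space of \cite[\S4, \S6]{RSZ2}. It is formally smooth of relative dimension $m-1$ over $O_{\breve F}$. The polarization of the universal object $X$ is $\theta$ times an isomorphism. Let $\ov\CE$ be the conjugate canonical lift, and let $\BV$ be the space of $O_F$-linear quasi-homomorphisms from $\ov\CE_{\ov k}$ to the framing object. It is the non-split hermitian space of dimension $m$. For $b\in\BV$, $L\subset\BV$ and $x\in\fku(\BV)$, let $\CZ(b)$, $\CZ(L)$ and $\CZ(x)$ be the loci where these lift to homomorphisms.

If $L'\subset\BV$ is modular of rank $j$, then the projection onto $L'$ lifts over $\CZ(L')$. There $X=(\ov\CE\otimes L')\times X'$, and $X\mapsto X'$ identifies $\CZ(L')$ with $\CN_{m-j}$.

We use the following known results.
\begin{enumerate}
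\item[(A)] For $b\neq0$, $\CZ(b)$ is a Cartier divisor, possibly empty. For a lattice $L$ of full rank, $\CZ(L)$ is a proper scheme, empty unless $L\subset L^\sharp$. The vectors which lift at a given $\ov k$-point form a lattice $\Lambda$ with $p\Lambda^\sharp\subset\Lambda\subset\Lambda^\sharp$. See \cite{KR}, \cite[\S2]{LZ} and \cite[\S2]{LL}.
\item[(B)] For a proper curve $C\subset\CN_\red$, the function $f_C(b)=\deg\CO(\CZ(b))|_C$ extends to a Schwartz function on $\BV$, and $\wh{f_C}=-f_C$. See \cite[\S6]{LZ} and \cite[\S2.6]{LL}.
\item[(C)] The period morphism from the generic fiber of $\CN$ to the projective space of $\BV\otimes_F\breve F$ is \'etale and equivariant. Its image contains exactly the weakly admissible classical points. Through $\Hom_{O_F}(T_p\ov\CE,T_pX)$, the geometric fiber over such a point is the set of modular lattices in a split hermitian space. See \cite[Ch.~5]{RZ} and \cite{Br}.
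\item[(D)] Let $\fkS=\breve\BZ_p[[t]]$, with Frobenius $\varphi(t)=t^p$, and let $R=\fkS/\sE$ with $\sE(0)=p$. Then $p$-divisible groups over $R$ and over $R/t^a$ are equivalent to Breuil windows over $\fkS$ and over $\fkS/t^a$. The equivalences respect base change and duality. If $p\neq0$ in $R$, the \'etale realization of the window gives the Tate module. See \cite[\S6]{La1} and \cite{La2,La3}.
\end{enumerate}

\section{Intersection numbers}\label{s:int}

\subsection{Multiplicities}
Let $\CM$ be a formal scheme, formally locally of finite type over $O_{\breve F}$, and let $Z\subset\CM$ be closed with ideal $J$. A \emph{bundle of equations} for $Z$ is a vector bundle $\CF$ on $Z$ with a surjection $\CF\to J/J^2$. It makes $\gr\CO_\CM=\bigoplus J^k/J^{k+1}$ a quotient of $S=\Sym\CF$. For a coherent graded $S$-module $G$ supported over a proper subscheme of $Z$, put
\begin{equation}\label{mult}
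 \mult(G)=\sum_i(-1)^i\chi\bigl(\Tor_i^S(G,\CO_Z)\bigr)=\sum_i(-1)^i\chi\bigl(\textstyle\bigwedge^i\CF\otimes G_{<k-i}\bigr),\qquad k\gg0 .
\end{equation}
The second equality comes from the Koszul complex, whose homology vanishes in large degrees. This number is additive in $G$ and unchanged by shifting the grading.

If $Z$ is a proper scheme, put $\mult(Z,\CM,\CF)=\mult(\gr\CO_\CM)$. By \eqref{mult}, it depends on the bundle of equations only through its class in $K^0(Z)$.

\begin{lemma}\label{div}
Let $B\subset\CM$ be a Cartier divisor such that $Z\cap B$ is a proper scheme.
\begin{enumerate}
\item Put $G\cdot B=\mult(G\otimes\CO_B)-\mult(\Tor_1^{\CO_\CM}(G,\CO_B))$. This is additive in $G$, and $\mult(Z\cap B,B,\CF)=\gr\CO_\CM\cdot B$.
\item If $Z\subset B$ and $\CO(-B)|_Z\to J/J^2$ lifts to an inclusion of a subbundle in $\CF$, then $\mult(Z,\CM,\CF)=\mult(Z,B,\CF/\CO(-B))$.
\end{enumerate}
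\end{lemma}

\begin{proof}
Filter the injection $\iota\colon\CO(-B)\to\CO_\CM$ by powers of $J$; in (2), shift the filtration on the source by one. By Artin--Rees, the spectral sequence of this filtered complex stops after finitely many steps. So $[\coker\gr\iota]-[\ker\gr\iota]=[\gr\CO_B]$, up to shifts of the grading. This gives (1). In (2), $\gr\iota$ is the derived tensor product of $\gr\CO_\CM$ with $\Sym(\CF/\CO(-B))$ over $S$, and the claim follows.
\end{proof}

\subsection{Equations for the endomorphism locus}

\begin{lemma}\label{obs}
Let $\CM$ be $\CN_m$ or the smooth locus of $\CM_n$, and let $x$ be an $O_F$-linear skew quasi-endomorphism of the framing object. Then the relative cotangent bundle $\Omega_\CM$ is a bundle of equations for $\CZ(x)$. The surjection is equivariant for the unitary group, and it changes sign with $x$.
\end{lemma}

\begin{proof}
Let $Z'$ be the first infinitesimal neighborhood of $\CZ(x)$. The endomorphism $x$ acts on the Dieudonn\'e crystals of $X$ and $X^\vee$ evaluated on $Z'$. Being $O_F$-linear and skew, it lies in the Lie algebra of the automorphism group of this polarized chain. That group acts on the local model. So $x$ defines a tangent vector to the local model at the Hodge filtration, i.e.\ a map $\Omega_\CM|_{Z'}\to\CO_{Z'}$. This map vanishes on a closed subscheme between $\CZ(x)$ and $Z'$ exactly when $x$ preserves the Hodge filtration there. By Grothendieck--Messing theory, this happens exactly when $x$ lifts. So the image of the map is the ideal of $\CZ(x)$.
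\end{proof}

\begin{lemma}\label{conormal}
In cases I--III let $m=n-1$, and let $\CL$ be the conormal line bundle of $\delta\colon\CN_m\to\CM_{m+1}$. Then $\CO(-\CZ(b))\cong\CL$ on $\CZ(b)$, for every $b\neq0$.
\end{lemma}

\begin{proof}
The image of $\delta$ lies in the smooth locus \cite[Rem.~10.1]{RSZ2}. Let $x_b=\left[\begin{smallmatrix}0&\epsilon b\\-h(\cdot,b)&0\end{smallmatrix}\right]$. Then $\delta^{-1}\CZ(x_b)=\CZ(b)$, so Lemma \ref{obs} gives a surjection $\delta^*\Omega\to\CO(-\CZ(b))$ on $\CZ(b)$. The reflection in $u_0$ fixes $\delta(\CN_m)$ pointwise and sends $x_b$ to $-x_b$. So the $(-1)$-eigenspace of this reflection in $\delta^*\Omega$ already surjects. That eigenspace lies in $\CL$, because the reflection acts trivially on $\Omega_{\CN_m}$.
\end{proof}

For a pair $(x,b)$ in $\BV$, the intersection $Z=\CZ(x)\cap\CZ(b)$ lies in $\CZ(L)$, where $L=\sum_{l<m}O_Fx^lb$. It is therefore a proper scheme. With $\CL$ taken from case I or III, define
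\begin{equation}\label{Int}
 \Int(x,b):=\mult(Z,\CZ(b),\Omega_\CN)=\mult(Z,\CN,\Omega_\CN\oplus\CL).
\end{equation}
The equality is Lemma \ref{div}(2).

\begin{proposition}\label{Intred}
The function $\Int$ vanishes on non-integral pairs, is locally constant, and is unchanged by reduction.
\end{proposition}

For the group version, local constancy is a theorem of Mihatsch \cite{M2}.

\begin{proof}
The first claim follows from (A). Over the noetherian scheme $\CZ(L)$, all sufficiently small vectors and endomorphisms lift. So $L$ and $Z$ do not change under a small perturbation of $(x,b)$, and neither does the last expression in \eqref{Int}.

Let $(x',b')$ be a reduction and let $\CN'=\CZ(L')\cong\CN_{m-j}$. By \eqref{block}, $Z$ equals $\CZ(x')\cap\CZ(b')\subset\CN'$. Let $J$ and $J'$ be its ideals in $\CN$ and $\CN'$. The space $\CN'$ is the transversal intersection of the divisors $\CZ(x^lb)$, $l<j$, and it is formally smooth. So there is an exact sequence
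\[
 0\longrightarrow\bigoplus_{l<j}\CO(-\CZ(x^lb))|_Z\longrightarrow J/J^2\longrightarrow J'/J'^2\longrightarrow0 .
\]
Pull it back along $\Omega_{\CN'}\oplus\CL\to J'/J'^2$. This gives a bundle of equations for $Z$ in $\CN$, of class $[\Omega_\CN]+[\CL]$. Now apply Lemma \ref{div}(2) $j$ times, in the completion of $\CN$ along $\CN'$.
\end{proof}

\part{Fourier transforms}

In this part $x$ is separable, and we use the notation of \S\ref{sep}.

\section{The orbital side}

Let $\chi_i$ be the quadratic character of $E_i/E_{0,i}$, and let $\psi_i=\psi\circ\tr$ on $E_{0,i}$. For $a,a'\in E_{0,i}^\times$ put
\[
 J_i(a,a',s)=\int_{E_{0,i}^\times}\psi_i(ta+a'/t)\,\chi_i(t)\,|t|^s\,\frac{dt}{|t|},
\]
summed over the shells $|t|=\text{const}$. A shell contributes only if $|ta|=|a'/t|$, or if both of these are below a fixed bound. So the sum is finite, and on bounded sets it has $O(1+\lvert\log|aa'|\rvert)$ terms. This justifies the interchanges of integrals below, for $s$ near $0$. Put $J=\prod J_i$.

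For a hermitian $E_i$-line $U$ and $u\in U$ with $a=\sq_E(u)\neq0$, we have the classical formula
\begin{equation}\label{hankel}
 \gamma(U)\,\wh{f\circ\sq_E}(u)=\int J_i(a,a',0)f(a')\,da' .
\end{equation}
If $E_i$ is split, this is a change of variables. If $E_i$ is a field, it follows by Fourier inversion in $a'$ from the Gauss integral
\[
 \int_U\psi(\langle u,u'\rangle)\,\psi_i(-\sq_E(u')/t)\,du'=\gamma(U)^{-1}\chi_i(t)\,|t|\,\psi_i(ta).
\]
In particular $J_i(a,a',0)=0$ if $\chi_i(aa')=-1$. Let $J_i'$ denote the derivative at $s=0$.

\begin{lemma}\label{rankone}
Let $i\in I$, let $0\neq u\in V_i$ and $a=\sq_E(u)$. Put $\kappa(v)=1/\max(\|u\|,\|v\|)$ on $V_i^-$. Then, as measures on $\sq_E(V_i^-)$,
\[
 J_i'(a,a')\,da'=-\tfrac12\log Q_i\cdot\gamma(V_i^-)\cdot(\sq_E)_*\bigl(\wh\kappa(v)\,dv\bigr).
\]
\end{lemma}

\begin{proof}
After rescaling $\psi_i$ and $\sq_E$, we may assume that $\psi_i$ has conductor $O_{E_{0,i}}$. Let $q$ be the residue cardinality of $E_{0,i}$. Put $a'=\sq_E(v)$ and $k=\val(aa')$, and index the shells by $l=\val(ta)$. Let $B$ run over the $O_i$-lattices in $V_i^-$, so that $1/\|v\|=\sum_B\one_B(v)/\vol B$.

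Suppose that $E_i/E_{0,i}$ is unramified, so that $k$ is odd and $Q_i=q^2$. Then $\kappa$ is the sum of $\one_B/\vol B$ over $\vol B>\vol(O_iu)$, plus $1/(q+1)$ times the term of the next smaller lattice. So $\wh\kappa(v)=\frac{k+1}2+\frac1{q+1}$ for $k\geq-1$, and it is $0$ otherwise. The integral of $\psi_i(ta+a'/t)$ over a shell is $1-q^{-1}$, $-q^{-1}$ or $0$, according as $\min(l,k-l)$ is $\geq0$, $=-1$ or $<-1$. Multiplying by $-\chi_i(a)(-1)^ll\log q$ and summing gives
\[
 J_i'(a,a')=\chi_i(a)(1+q^{-1})\,\wh\kappa(v)\log q .
\]
Now use $\gamma(V_i^-)=-\chi_i(a)$ and $(\sq_E)_*dv=(1+q^{-1})\,da'$.

Suppose that $E_i/E_{0,i}$ is ramified, so that $Q_i=q$. Then $\kappa$ is the sum of $\one_B/\vol B$ over $\vol B\geq\vol(O_iu)$. So $\wh\kappa(v)=\max(k+2,0)$. The shell $l=k/2$ contributes nothing, by the substitution $t\mapsto a'/(at)$. The other shells vanish unless $k\geq-1$ and $l\in\{-1,k+1\}$. At $s=0$ these two give $\chi_i(a)G$ and $\chi_i(a')G$, for one Gauss sum $G$. Hence $J_i'(a,a')=-\chi_i(a')G\,\wh\kappa(v)\log q$. Finally, apply \eqref{hankel} to $U=V_i^-$ at a small vector. It gives $2\chi_i(a')G\,da'=\gamma(V_i^-)(\sq_E)_*dv$.
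\end{proof}

\begin{proposition}\label{FOrb}
The functions $\Orb=\Orb(x,\cdot)$ and $\del=\del(x,\cdot)$ on $V$ are locally integrable.
\begin{enumerate}
\item We have $\wh{\Orb}=\gamma(V)\Orb$.
\item Suppose that $\Orb=\Lat$ for all pairs, and that $V$ is non-split. Then
\[
 \del+\wh{\del}=-\tfrac12\sum_{i\in I}\log Q_i\cdot K_i\Lat(x,\cdot).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Identify $V_0$ with $E_0$ by $b\mapsto1$, and put $a=\sq_E(b)$ and $\chi=\prod\chi_i$. The condition $b\in\Lambda\cap\Lambda^*$ becomes $1\in\Lambda$, $a\in\Lambda^{\tr}$, where $\Lambda^{\tr}$ is the trace dual. The admissible lattices and the $d_\Lambda$ do not depend on $a$, and there are finitely many $E_0^\times$-orbits of them. So $\Orb(x,b;s)$ equals
\[
 O(a,s)=\int_{E_0^\times}\Psi_s(t^{-1},ta)\,\chi(t)\,|t|^s\,\frac{dt}{|t|},
\]
where $\Psi_s$ is a finite linear combination of functions $\one_\Lambda\otimes\one_{\Lambda^{\tr}}$. Thus $O(a,0)$ and its $s$-derivative have bounded support and logarithmic growth, which gives local integrability.

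We have $\Psi_s(\alpha,\beta)=\int\Psi_s(\alpha',\beta')\psi(\tr(\alpha\beta'+\alpha'\beta))\,d\alpha'd\beta'$. Insert this above, and substitute $\alpha'=1/t'$, $\beta'=t'a'$ and $t\mapsto tt'$. We obtain
\begin{equation}\label{funct}
 O(a,s)=\int_{E_0}J(a,a',s)\,O(a',s)\,da' .
\end{equation}
At $s=0$ this is (1), by \eqref{hankel}.

For (2), differentiate \eqref{funct}. The term in which $O$ is differentiated is $-\wh{\del}$. In the term in which $J_i$ is differentiated, each $a'_l$ with $l\neq i$ must be represented by $V_l$. Since $\Lat$ vanishes on $V$, we must then have $i\in I$, with $a'$ represented by $V^{(i)}$. By \eqref{hankel}, integration over the $a'_l$ gives $\prod_{l\neq i}\gamma(V_l)=\gamma(V_i^-)^{-1}$ times the partial Fourier transform of $\Lat$ in $u^i$. Since $\Lat$ is its own Fourier transform, this equals its partial Fourier transform in $V_i^-$. Lemma \ref{rankone} and Plancherel's formula finish the proof.
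\end{proof}

\section{Points with complex multiplication}\label{s:CM}

Let $K/\breve F$ be a finite extension, with normalized valuation $v_K$, and let $z\in\CN(O_K)$. For $u\in\BV$ let $f_z(u)\leq\infty$ be the length of $z^{-1}\CZ(u)$.

\subsection{A chain of modules}
Write $O_K=\fkS/\sE$ as in (D), and put $\sE_j=\varphi^j(\sE)$. Let $M$ be the module of $O_F\otimes\fkS$-linear maps from the window of $\ov\CE$ to that of $X_z$. It is free of rank $2m$ over $\fkS$, and it is self-dual for $\langle\ ,\ \rangle$. It has an isometric Frobenius $\varphi^*M[1/\sE]\cong M[1/\sE]$, and $(M/t)[1/p]=\BV\otimes\breve\BZ_p$. We write $\varphi N$ for the module generated by the image of a module $N$ under Frobenius. By the signature condition, $M\cap\varphi M$ has colength one in both $M$ and $\varphi M$ at the prime $\sE$.

A \emph{modification} is a finite free $\fkS$-module $N$ which agrees with $M$ after inverting finitely many $\sE_j$. Intersections of two modifications are reflexive, hence free. Since $\sE_j$ is a unit in $(\fkS/t^a)[1/p]$, we have $N/t^a\subset(M/t^a)[1/p]$. Each $u\in\BV$ has a unique $\varphi$-fixed lift to this last module. Put
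\[
 f_N(u)=\sup\{\,a\geq0\mid u\in N/t^a\,\}.
\]
Then $f_M=f_z$ by (D), and $f_{\varphi N}=p\,f_N$.

Say that $N\subset N'$ has \emph{colength one} if its determinant is some $\sE_j$. As $\sE_j$ is not in the square of the maximal ideal, $N'/N$ is then isomorphic to the valuation ring $\fkS/\sE_j$, in which we give $t$ valuation $1$. This quotient has no $t$-torsion. Hence
\begin{equation}\label{star}
 \text{\emph{if $u\in N'/t^a$, then $\min(f_N(u),a)$ is the valuation of its class in $(N'/N)/t^a$.}}
\end{equation}

\begin{lemma}\label{key}
Suppose that $\underline N=N\cap\varphi N$ has colength one in both $N$ and $\varphi N$. Let $d(N)$ be the largest $a$ with $N/t^a=\varphi N/t^a$, and let $L(N)=\BV\cap(N/t)$. Then
\[
 f_N=f_{\underline N}+d(N)\,\one_{L(N)} .
\]
\end{lemma}

\begin{proof}
Let $\ov N$ be the reflexive hull of $N+\varphi N$. Then $\varphi N/\underline N\to\ov N/N$ is an injection of lines over one valuation ring, and its valuation is $d(N)$. Both sides of the formula vanish outside $L(N)$. Suppose that $f_N(u)\geq a>0$. Then $u\in\varphi N/t^{pa}$. Let $a'$ be the valuation of its class modulo $\underline N$. By \eqref{star}, after truncation at $pa$, we have $f_{\underline N}(u)=a'$ and $f_N(u)=a'+d(N)$. Take $a=f_N(u)$ if this is finite, and let $a\to\infty$ otherwise.
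\end{proof}

Put $M_j=M\cap\varphi M\cap\dotsb\cap\varphi^jM$, so that $M_{j+1}=M_j\cap\varphi M_j$. At the prime $\sE_l$, the module $\varphi^iM$ takes one value for $i\leq l$ and another for $i>l$. It follows that $M_{j+1}$ has colength one in $M_j$ (at $\sE_j$) and in $\varphi M_j$ (at $\sE$). Put $d_j=d(M_j)$ and $L_j=L(M_j)$.

\begin{proposition}\label{chain}
We have $f_z=\sum_{j\geq1}d_j\one_{L_j}$, with $d_j\leq v_K(p)$, and $\vol L_j=p^{-j}$ whenever $d_j>0$. In particular $f_z$ is square-integrable with compact support. Moreover
\[
 f_z+\wh{f_z}=\lim_{j\to\infty}p^{-j}f_{M_j^\sharp} .
\]
\end{proposition}

\begin{proof}
For $j\geq1$, the cyclic module $\ov{M_j}/(M_j+\varphi M_j)$ has length $d_j$ and is killed by $\sE$ and $\sE_j$. So $d_j\leq v_K(p)$. If $d_j>0$, then $M_j/t$ is $\varphi$-stable and hence equals $L_j\otimes\breve\BZ_p$. It has colength $j$ in a self-dual lattice, so $\vol L_j=p^{-j}$. As $\BV$ has no modular lattice, $d_0=0$.

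If $d_j=0$, then $M_{j+1}/t=(M_j/t)\cap\varphi(M_j/t)$, and so $L_{j+1}=L_j$. The colength of $M_j/t$ tends to infinity, so $d_j>0$ for infinitely many $j$. Lemma \ref{key} now gives the first formula; both sides are infinite on $\bigcap L_j$.

For $j\geq1$ we have $\ov{M_j}=\varphi M_{j-1}$. Dually $M_j^\sharp\cap\varphi M_j^\sharp=\varphi M_{j-1}^\sharp$, and $d(M_j^\sharp)=d_j$. By Lemma \ref{key}, $f_{M_j^\sharp}=p\,f_{M_{j-1}^\sharp}+d_j\one_{L_j^\sharp}$. Hence
\begin{equation}\label{partial}
 p^{-j}f_{M_j^\sharp}=f_z+\sum_{l\leq j}d_l\,p^{-l}\,\one_{L_l^\sharp},
\end{equation}
and the last sum tends to $\wh{f_z}$.
\end{proof}

\subsection{Evaluation of the limit}
Let $C$ be the completed algebraic closure of $K$. Put $A=W(O_{C^\flat})$ and $A'=W(C^\flat)$. Embed $\fkS$ in $A$ by sending $t$ to the Teichm\"uller lift of a compatible system of $p$-power roots of the uniformizer. Then $\Lambda=(M\otimes A')^{\varphi=1}$ is the modular lattice attached to $z$ in (C).

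Now suppose that $z\in\CZ(x)$. Then $E$ acts on $M[1/p]$. It acts on the line $((M+\varphi M)/M)[1/p]$ through a homomorphism $\tau\colon E\to K$, and on the dual line $((M+\varphi M)/\varphi M)[1/p]$ through its conjugate. The isocrystal $\BV\otimes\breve\BZ_p$ has slope zero, so these two homomorphisms factor through the same field. Thus $\tau$ is an embedding of some $E_i$ with $i\in I$; say $i=1$.

Write $\BV=\BV_1\oplus\BV_2$, where $\BV_2$ is the sum of the other components, and correspondingly $M[1/p]=M^1\oplus M^2$. The $\varphi$-module $M\cap M^2$ is \'etale, so $M^2=\BV_2\otimes\fkS$. Hence $V:=\Lambda[1/p]=V_1\oplus\BV_2$. Since $V$ is split, $V_1=\BV_1^-$ and $V=\BV^{(1)}$.

\begin{theorem}\label{CM}
At every $u=(u_1,u_2)\in\BV$ with $u_1\neq0$,
\[
 f_z+\wh{f_z}=v_K(\tau\pi_1)\cdot K_1\one_\Lambda .
\]
\end{theorem}

\begin{proof}
\emph{Step 1: an auxiliary module.} The ring $O_1\otimes\fkS$ is a product of regular local rings. Let $\sE_\tau$ generate the kernel of its map to $O_K$ given by $\tau$. Choose a generator $\zeta$ of $M^1$ over $E_1\otimes\fkS$ such that $(O_1\otimes A')\zeta$ is spanned by a lattice in $V_1$. Then $\varphi\zeta=\ov\sE_\tau\sE_\tau^{-1}\zeta$, up to a unit of $O_1\otimes\fkS$.

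If a vector $\alpha$ over $A'$ satisfies $\varphi\alpha=B\alpha$, with $B$ a matrix over $A$, then $\alpha$ has entries in $A$. This is seen modulo $p$ by comparing valuations, and modulo $p^k$ by induction. So there is $\mu\in O_1\otimes A$, invertible in $O_1\otimes A'$, with $\varphi\mu=\ov\sE_\tau\mu$. Put
\[
 M^+=(E_1\otimes A)\mu^{-1}\zeta\oplus(\BV_2\otimes A),\qquad M^+(\Lambda')=M^+\cap(\Lambda'\otimes A')
\]
for any $\BZ_p$-lattice $\Lambda'\subset V$. Frobenius multiplies $\mu^{-1}\zeta$ by a unit times $\sE_\tau^{-1}$. By the same remark, $V\subset M^+$.

The $A$-module $M^+(\Lambda')$ is free and spans $\Lambda'\otimes A'$. This is clear if $\Lambda'$ is the sum of an $O_1$-lattice in $V_1$ and a lattice in $\BV_2$. It is inherited by a sublattice of index $p$, since we then take the kernel of a map onto a free $O_{C^\flat}$-module of rank one. Also $M^+(\Lambda')\subset\varphi M^+(\Lambda')$, and the determinant of this inclusion is $\sE$.

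Every $w\in\BV_1\oplus V_1\oplus\BV_2$ gives $\varphi$-fixed elements of $M^+/t^a$, where now $a$ is rational. The definition of $f_N$ and statement \eqref{star} carry over to $A$, and we put $g_{\Lambda'}(w)=f_{M^+(\Lambda')}(w)$. If this number is finite, it is the least valuation of the Teichm\"uller coefficients of negative powers of $p$ in the coordinates of $w$. So the supremum is attained.

\emph{Step 2: a distribution relation.} We claim that for $\Lambda'\subset\Lambda''$,
\begin{equation}\label{dist}
 g_{\Lambda''}(w)=\sum_{v\in\Lambda''/\Lambda'}g_{\Lambda'}(w-v).
\end{equation}
We may assume that the index is $p$. Put $N'=M^+(\Lambda')$ and $N''=M^+(\Lambda'')$. Choose a generator $\varepsilon$ of $N''/N'\cong O_{C^\flat}$, and let $\beta\,\varphi\varepsilon$ be its image in $\varphi N''/\varphi N'$. The classes of the $v$ are $\xi_v\varepsilon$, where the $\xi_v$ are the $p$ roots of $\xi^p=\beta\xi$.

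Let $a=g_{\Lambda''}(w)$. Each term on the right of \eqref{dist} is at most $a$, so we may assume $a>0$. Suppose that $a$ is finite. Choose $w_0\in N''$ representing $w$ modulo $t^a$, with class $\xi\varepsilon$. Then $g_{\Lambda'}(w-v)=\min(\val(\xi-\xi_v),a)$. The element $\varphi w_0$ represents $w$ modulo $t^{pa}$. So $\varphi w_0-w_0=t^aw_1$ with $w_1\in\varphi N''$, and $w_1$ generates $\varphi N''/N''$ by \eqref{star}. In particular $\val(\xi^p-\beta\xi)\geq a$.

If $\beta$ is a unit, the roots are distinct modulo the maximal ideal. So one term in \eqref{dist} is $a$ and the others vanish. If $\beta$ is not a unit, then $w_1$ must generate $\varphi N''/\varphi N'$, since $w_1$ and $N''$ together do. Hence $a=\val(\xi^p-\beta\xi)=\sum_v\val(\xi-\xi_v)$, as claimed. If $a=\infty$, the same congruence with any finite $a'$ shows that some term is at least $a'/p$. This proves \eqref{dist}.

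For an $O_1$-lattice $\fka\subset V_1$, define $g_\fka$ on $\BV_1\oplus V_1$ in the same way, using the first summand of $M^+$. It also satisfies \eqref{dist}. For $\fka\subset\Lambda$ we obtain
\begin{equation}\label{dist2}
 g_\Lambda(u_1,u_2)=\sum_{v\in V_1/\fka}\one_\Lambda(v,u_2)\,g_\fka(u_1-v).
\end{equation}

\emph{Step 3: $g_\Lambda=f_z+\wh{f_z}$ when $u_1\neq0$.} If $f_z(w)=\infty$, then $w$ is a $\varphi$-fixed element of $M$. There is no such element $\alpha\zeta\neq0$ in $M^1$. Indeed, counting zeros in $\ov\sE_\tau\varphi(\alpha)\sim\sE_\tau\alpha$ shows that $\alpha$ would be a unit, whereas $\ov\sE_\tau$ and $\sE_\tau$ are coprime. So $\bigcap L_j\subset\Lambda_2:=\Lambda\cap\BV_2$, and $f_z(u)$ is finite.

Put $a_j=f_{M_j^\sharp}(u)$. Suppose that all $a_j$ vanish. By \eqref{partial}, $u\notin\bigcup L_j^\sharp=(\bigcap L_j)^\sharp$. So $u_2$ is not in $\Lambda_2^\sharp$, which is the projection of $\Lambda$ to $\BV_2$. Then $g_\Lambda(u)=0$ by \eqref{dist2}.

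Otherwise $a_j\to\infty$. We have $M_j^\sharp[1/p]=\prod_{l<j}\varphi^l(\sE_\tau)^{-1}M^1\oplus M^2$, and $M_j^\sharp$ spans $\Lambda\otimes A'$. Hence
\[
 M_j^\sharp\otimes A\subset\varphi^jM^+(\Lambda),
\]
with cokernel killed by the norm $\mu_0\in A\smallsetminus pA$ of $\mu$. In particular $a_j\leq p^jg_\Lambda(u)$. Consider the map
\[
 (M_{j+1}^\sharp/M_j^\sharp)\otimes A\longrightarrow\varphi^{j+1}M^+(\Lambda)/\varphi^jM^+(\Lambda)
\]
of lines over $A/\sE_j$. Its cokernel is killed by $\mu_0$, so for large $j$ its valuation is at most $c_0=\val(\mu_0\bmod p)$. Since $\varphi M_j^\sharp\subset M_{j+1}^\sharp$, the vector $u$ has a class in the source modulo $t^{pa_j}$. This class has valuation $a_j$. Once $a_j+c_0<pa_j$, \eqref{star} gives $p^jg_\Lambda(u)\leq a_j+c_0$. Now apply Proposition \ref{chain}.

\emph{Step 4: the function $g_\fka$.} Put $Q=Q_1$. The function $g_\fka$ satisfies the ultrametric inequality, and $g_{\alpha\fka}(\alpha w)=g_\fka(w)$ for $\alpha\in E_1^\times$. It is positive, because over $\breve\BZ_p$ the first summand of $M^+$ has non-zero slope, and so has no non-zero fixed vector. It is finite on $V_1\smallsetminus\fka$. It is also finite off $V_1$, by Step 3, \eqref{dist2} and scaling.

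Let $r$ be its value on $\pi_1^{-1}\fka\smallsetminus\fka$, and put $d=(Q-1)r$. By \eqref{dist},
\[
 g_\fka(\pi_1w)=Q\,g_\fka(w)\ \text{ if }g_\fka(w)<r,\qquad g_\fka(\pi_1w)=g_\fka(w)+d\ \text{ if }g_\fka(w)>r,
\]
and $g_\fka(\pi_1w)\geq Qr$ if $g_\fka(w)=r$. The ring $O_1$ acts through $\tau$ on the line which computes $g_\fka$ in \eqref{star}. Taking $g_\fka(w)$ large and finite, we find $d=v_K(\tau\pi_1)$.

It follows that for $w\neq0$ the ratio $g_\fka(w)/\vol\fka$ has a constant value $\nu(w)$ for all small $\fka$. The function $\nu$ is ultrametric, $\nu(\pi_1w)=Q\nu(w)$, and $\nu(v)=d/\|v\|$ for $v\in V_1$. By \eqref{dist2},
\begin{equation}\label{nu}
 g_\Lambda(u_1,u_2)=\int_{V_1}\one_\Lambda(v,u_2)\,\nu(u_1-v)\,dv .
\end{equation}
It remains to show that $\nu(u_1-v)=d/\max(\|u_1\|,\|v\|)$.

\emph{Step 5: the values of $\nu$.} We have $f_z=g_\Lambda-\wh{f_z}$, and $\wh{f_z}$ is locally constant. Let $\mathfrak b\subset\BV_1$ be an $O_1$-lattice. By \eqref{dist2} and Step 4, $f_z$ differs from $d\sum_{k\geq0}\one_{\pi_1^k\mathfrak b}\otimes\one_{\Lambda_2}$ by a Schwartz function. So for large $u_1$,
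\[
 g_\Lambda(u_1,0)=\wh{f_z}(u_1,0)=d\vol(\Lambda_2)/\|u_1\| .
\]
By \eqref{nu}, the left side is $\vol(\Lambda\cap V_1)\,\nu(u_1)$. Since $\Lambda$ is self-dual, $\vol(\Lambda\cap V_1)=\vol(\Lambda_2)$. Thus $\nu(u_1)=d/\|u_1\|$ on $\BV_1$. The ultrametric inequality now settles the case $\|u_1\|\neq\|v\|$.

Suppose that $\|u_1\|=\|v\|$. Then $\lambda=\sq_E(u_1)/\sq_E(v)$ is a unit which is not a norm, so $E_1/E_{0,1}$ is ramified. Take $\fka$ small, and put $a=g_\fka(u_1)=g_\fka(v)$. Let $\alpha,\alpha'\in O_1\otimes A/t^a$ be the coordinates of $u_1$ and $v$ in the rank one module which defines $g_\fka$. Computing both hermitian norms in terms of $\zeta$ gives $\alpha\ov\alpha=\lambda\,\alpha'\ov{\alpha'}$.

Reduce modulo $\pi_1$. The ring becomes a product of copies of $O_{C^\flat}/t^a$, and the conjugation becomes trivial. The least valuation of a component of $\alpha$ is $g_{\pi_1\fka}(u_1)=a/Q$. If $\nu(u_1-v)>\nu(u_1)$, then all components of $\alpha-\alpha'$ have valuation greater than $a/Q$. Since $2a/Q<a$, the relation $\alpha^2=\lambda\alpha'^2$ then forces $\lambda\equiv1$. So $\lambda$ is a norm, a contradiction.
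\end{proof}

\section{The geometric side}

\begin{proposition}\label{FInt}
The function $\Int=\Int(x,\cdot)$ on $\BV$ is locally integrable, and
\[
 \Int+\wh{\Int}=\sum_{i\in I}\frac{\log Q_i}{\log q_F}\cdot K_i\Lat(x,\cdot).
\]
\end{proposition}

\begin{proof}
We first describe $\CZ(x)$. By (A) and \S\ref{sep}, its reduced subscheme is covered by finitely many $\Gamma$-orbits of proper schemes.

Its special fiber is a scheme. Otherwise it would have a $\ov k[[t]]$-point not factoring through $\CN_\red$. Form $M$ for this point, with $\sE=p$. Then $M[1/p]$ is free over $E\otimes\fkS$ on one generator $\zeta$, and $\varphi\zeta=\alpha\zeta$ for a unit $\alpha$. We have $\alpha/\alpha(0)\in1+t(O_E\otimes\fkS)$. Multiplying $\zeta$ by $\prod_{l\geq0}\varphi^l(\alpha/\alpha(0))$ makes $\alpha$ constant. Hence $\BV\subset M[1/p]$, and the point lies in $\CZ(L)$ for a lattice $L$ of full rank. This contradicts (A).

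Its generic fiber is reduced of dimension zero. Indeed, $\CZ(x)$ is fixed by $\exp(p^2x)$, which has $m$ reduced fixed points on the period space, namely the eigenlines of $x$. The Harder--Narasimhan filtration at an eigenline is $E$-stable. So the eigenline is weakly admissible exactly when it belongs to a field $E_i$. By (C) and Tate's full faithfulness theorem, the geometric points of the generic fiber of $\CZ(x)$ correspond to triples consisting of an index $i\in I$, one of the $[E_i:F]$ eigenlines belonging to $E_i$, and an $x$-stable modular lattice in $\BV^{(i)}$. If $v_F$ is the valuation with $v_F(\pi)=1$, then $[E_i:F]\,v_F(\pi_i)=\log Q_i/\log q_F$. So by Theorem \ref{CM} and \S\ref{sep}, the sum $\sum_zf_z$ over the closed points of the generic fiber satisfies the formula of the proposition.

By Lemma \ref{div}(1), $\Int(x,b)=G\cdot\CZ(b)$, where $G$ is the graded ring of $\CO_\CN$ along $\CZ(x)$. It has dimension $m$, and it is a quotient of $S=\Sym\Omega_\CN|_{\CZ(x)}$. By the previous paragraph, $S\to G$ is an isomorphism after inverting $p$. So there is a map
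\[
 G\longrightarrow\bigoplus_zS\otimes O_{K_z},
\]
where $K_z$ is the residue field of $z$. Its kernel and cokernel are killed by a power of $p$ and have dimension at most $m$. The target contributes $\sum_zf_z(b)$.

The kernel and cokernel have finite $\Gamma$-equivariant d\'evissages into finitely many $\Gamma$-orbits of graded $S$-modules $G'$. Each $G'$ has dimension at most $m$ and lives over a proper variety $Y\subset\CN_\red$. Since $\Omega_\CN$ has rank $m-1$, the Riemann--Roch theorem \cite[Th.~18.3]{Fu} shows that $\sum_l(-1)^l[\Tor_l^S(G',\CO_{\CZ(x)})]$ is a rational combination of classes of curves and points on $Y$. A curve $C$ contributes $f_C(b)$ to $G'\cdot\CZ(b)$, and a point contributes $0$. Thus $\Int-\sum_zf_z$ is the sum of the $\Gamma$-translates of a finite combination of functions $f_C$. By (B), its Fourier transform is its negative.
\end{proof}

\part{Results}

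\section{A vanishing theorem}

The following is the uncertainty principle of \cite{BP,LZ}.

\begin{lemma}\label{unc}
Let $V=V_1\perp V_2$ with $V_1\neq0$, and let $\sigma$ be a self-adjoint automorphism of $V_1$. Let $D$ be locally integrable on $V$. If $D$ is supported where $\theta^{-2}h(\sigma u_1,u_1)\in\BZ_p$, and $\wh D$ is supported where $\theta^{-2}h(\sigma^{-1}u_1,u_1)\in p\BZ_p$, then $D=0$.
\end{lemma}

\begin{proof}
Let $\SL_2(F_0)$ act in the variable $u_1$, by the Weil representation of the form $\theta^{-2}h(\sigma u_1,u_1)$. The hypotheses say that $D$ is fixed by the upper unipotent matrices over $\BZ_p$ and by the lower ones over $p^{-1}\BZ_p$. These generate $\SL_2(F_0)$. So $D$ is supported on the null cone of the form, which has measure zero.
\end{proof}

\begin{theorem}\label{vanish}
Let $D$ be a function on isomorphism classes of pairs, in all split spaces or in all non-split spaces. Suppose that
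\begin{enumerate}
\item $D$ is locally constant, and vanishes on non-integral pairs and in dimension $0$;
\item $D$ is unchanged by reduction;
\item for separable $x$, the function $D(x,\cdot)$ is locally integrable, and its Fourier transform is $\pm D(x,\cdot)$.
\end{enumerate}
Then $D=0$.
\end{theorem}

\begin{proof}
Assume that $D$ vanishes in dimensions less than $m$. By \eqref{rho},
\begin{equation}\label{ind}
 D(x,b)=0\quad\text{for every integral pair, of any dimension, with }\rho(x,b)<m .
\end{equation}
Let $\dim V=m$. By (1) it suffices to treat a separable $x$. Let $P$ be its characteristic polynomial. If $D(x,b)\neq0$, then $\rho(x,b)=m$, that is,
\begin{equation}\label{supp}
 h(rb,b)\in\theta\pi O_F\quad\text{for all }r\in O_F[x].
\end{equation}
If $F/F_0$ is unramified, Lemma \ref{unc} with $V_1=V$ and $\sigma=1$ finishes the proof. Let $F/F_0$ be ramified.

Suppose that $P\not\equiv T^m\bmod\pi$. Let $V_1$ be the summand on which $x$ is a unit, and let $\sigma=x/\pi$. By \eqref{supp}, the numbers $h(x^{\pm1}b_1,b_1)$ lie in $\pi^2O_F$. They are purely imaginary, so they lie in $\pi^3\BZ_p$. Lemma \ref{unc} applies again.

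Suppose that $P\equiv T^m\bmod\pi$. By Lemma \ref{unc} with $\sigma=1$, it suffices to show that $D(x,b)=0$ when \eqref{supp} holds and $\sq(b)$ is a unit. In that case the polynomial
\[
 B(T)=\varpi^{-1}P(T)\,h\bigl((T-x)^{-1}b,b\bigr)
\]
lies in $O_F[T]$ and is non-zero modulo $\pi$. Let $k<m$ be the order at $T=0$ of its reduction. As $h(x^lb,b)$ is purely imaginary for odd $l$, the integer $k$ is odd.

Put $j=2m$. Let $L'$ be the modular lattice with basis $b_0,\dotsc,b_{j-1}$ and $h(b_l,b_{l'})=(-1)^l\pi\,\delta_{l+l',j-1}$. On $\wt V=L'_F\perp V$ define a skew endomorphism by
\[
 \wt xb_l=b_{l+1}\ \ (l<j-1),\qquad\wt xb_{j-1}=b,\qquad\wt xv=xv-\pi^{-1}h(v,b)\,b_0\ \ (v\in V).
\]
Then $(\wt x,b_0)$ is an integral pair with reduction $(x,b)$, and the characteristic polynomial of $\wt x$ is $T^jP+\pi B$. By (1) we may perturb $\wt x$ so that it becomes separable, keeping $D(\wt x,b_0)$ and keeping this polynomial modulo $\pi^2$. We show that $D(\wt x,\cdot)=0$.

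By the Newton polygon, the characteristic polynomial factors as $P_1P_2$. Here $P_1$ is an Eisenstein polynomial of odd degree $j+m-k>j$, and $P_2\equiv T^k\bmod\pi$. Put $R=O_F[\wt x]$ and $R_l=O_F[T]/P_l$. Then $R\subset R_1\times R_2$, and correspondingly $\wt V=\wt V_1\perp\wt V_2$. The ring $R_1$ is a discrete valuation ring. We claim that
\begin{equation}\label{idem}
 R_1\times0\subset R+\pi^{-1}\wt x^jR .
\end{equation}
The element $\pi^{-1}\wt x^j$ has negative valuation in the first factor. So any $r_1\in R_1$ is the first component of some $(r_1,r_2)\in\pi^{-1}\wt x^jR$. In $R_2$ we have $\wt x^j\in\pi^2R_2$. Hence $r_2\in\pi R_2$ and $P_1(\wt x)R_2=\pi R_2$. So $(0,r_2)\in P_1(\wt x)R\subset R$, which proves \eqref{idem}.

Now let $D(\wt x,u)\neq0$. Then $(\wt x,u)$ is integral, and $\rho(\wt x,u)\geq m$ by \eqref{ind}. An ideal of dimension at least $m$ in $R/\pi=\mathbb F_p[T]/T^{j+m}$ contains $T^j$. So $h(ru,u)\in\pi O_F$ for all $r\in R+\pi^{-1}\wt x^jR$. By \eqref{idem}, $u_1$ lies in the largest $R_1$-lattice $L_1\subset\wt V_1$ with $L_1\subset L_1^\sharp$. Thus $D(\wt x,\cdot)$ is supported on $L_1\times\wt V_2$. By (3), it is also invariant under translation by $L_1^\sharp$. But $L_1\neq L_1^\sharp$, since $\wt V_1$ has odd dimension. Hence $D(\wt x,\cdot)=0$.
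\end{proof}

\begin{corollary}\label{pairs}
We have $\Orb(x,b)=\Lat(x,b)$ for all pairs. For all pairs in the spaces $\BV$,
\[
 2\del(x,b)=-\Int(x,b)\cdot\log q_F .
\]
\end{corollary}

\begin{proof}
The function $\Orb-\Lat$ satisfies the hypotheses of Theorem \ref{vanish}, by \S\ref{s:pairs} and Proposition \ref{FOrb}(1). This proves the first claim. Then $2\del+\Int\cdot\log q_F$ satisfies them too, by Lemma \ref{red} and Propositions \ref{Intred}, \ref{FOrb}(2) and \ref{FInt}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:proof}

The conormal bundle $\CC$ of $\Delta$ is the pullback of $\Omega_{\CM_n}$. We show in each case that $Z=\Delta\cap\Delta_x$ is the preimage of $\CZ(x)\subset\CM_n$ in $\Delta$, and that it is a proper scheme. Then $\CC$ is a bundle of equations for $Z$, by Lemma \ref{obs}, and \eqref{def} is $\mult(Z,\Delta,\CC)$. The formal scheme $\Delta$ is regular of dimension $n-1$, which is the rank of $\CC$. So if $Z$ is artinian, it is a complete intersection. In that case $\gr\CO_\Delta=\Sym\CC|_Z$, and the multiplicity is the length of $Z$. This gives (1). For (2) and (3), we express each quantity in terms of pairs and apply Corollary \ref{pairs}.

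\subsection{Cases I--III}
Write matching regular semi-simple elements as
\[
 x=\begin{bmatrix}x^\flat&\epsilon b\\-h(\cdot,b)&\theta d\end{bmatrix},\qquad Y=\theta\begin{bmatrix}y&\epsilon\beta\\-\beta'&d\end{bmatrix}.
\]
Then $(x^\flat,b)$ is a pair in $u_0^\perp$. Matching means that some isomorphism $u_0^\perp\cong F^{n-1}$ carries $x^\flat/\theta$, $b$, $\theta^{-2}h(\cdot,b)$ to $y$, $\beta$, $\beta'$. It identifies $V_0$ with $F_0^{n-1}$. All terms vanish unless $d\in\BZ_p$, which we assume.

Writing the orbital integral as a sum over the lattices $g\BZ_p^{n-1}$ gives
\begin{equation}\label{trans}
 \Orb(Y,\phi',s)=c\,\eta(\det\bb)\,\lvert\det\bb\rvert^s\Orb(x^\flat,b;s).
\end{equation}
Both $\eta(\det\bb)$ and $\omega(Y)$ are constant multiples of $\eta(\det(y^l\beta)_l)$. We define $c$ by $c\,\eta(\det\bb)\,\omega(Y)=1$. In the unramified cases this gives $c=\eta(\epsilon)^{n-1}$.

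For $x\in\fku(W)$, the orbital integral of $\phi$ is $\Lat(x^\flat,b)$, because the modular lattices form one orbit. For $x\in\fku(\BW)$, the space $u_0^\perp$ is non-split and $\Lat(x^\flat,b)=0$. This proves (2), and shows that $\omega(Y)\del(Y,\phi')=\del(x^\flat,b)$ for $x\in\fku(\BW)$.

Under $\Delta\cong\CN_{n-1}$, the scheme $Z$ is the locus where $x$ lifts to $X^\flat\times\ov\CE$. This is $\CZ(x^\flat)\cap\CZ(b)$. By Lemma \ref{conormal}, $[\CC]=[\Omega_{\CN_{n-1}}]+[\CL]$ on $Z$. So $\lInt(x)=\Int(x^\flat,b)$ by \eqref{Int}, and (3) follows.

\subsection{Case IV}
Put $b=\pi u_0$. Then $(x,b)$ is a pair of dimension $n$, with $\sq(b)=1$. If $Y$ matches $x$, some isomorphism with $F^n$ carries $x$, $b$, $\varpi^{-1}h(\cdot,b)$ to $Y$, $e$, ${}^te$. The lattices with $b\in\Lambda\cap\Lambda^*$ become the lattices $g\BZ_p^{n-1}\oplus\BZ_pe$. So \eqref{trans} holds with $(x,b)$ in place of $(x^\flat,b)$, and we define $c$ in the same way.

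A modular lattice $\Lambda\subset W$ contains $\pi u_0$ if and only if $\Lambda+O_Fu_0$ is the orthogonal sum of $O_Fu_0$ and an almost $\pi$-modular lattice. So the orbital integral of $\phi$ is $\Lat(x,b)$. This proves (2).

By a theorem of Yao \cite[Th.~5.5]{Y}, recalled in \cite[\S1]{LRZ}, the second projection maps $\Delta$ isomorphically onto $\CZ(\pi u_0)\subset\CN_n$. We claim that it maps $Z$ onto $\CZ(x)\cap\CZ(\pi u_0)$. Put $X^\pm=\delta^\pm(X^\flat)$ and $X'=X^\flat\times\ov\CE$. We must show that if $x$ lifts to a homomorphism between $X^-$ and $X^+$, then it lifts to an endomorphism of each.

By duality, $x$ lifts in both directions. The map $X^+\times X^-\to X'$ is surjective on Dieudonn\'e modules, so $x$ lifts to an endomorphism of $X'$. At a geometric point, let $D'$ be the Dieudonn\'e module of $X'$. Then $x$ acts as a skew endomorphism on the orthogonal plane $D'/\pi D'^\vee$. It therefore preserves both isotropic lines, and these correspond to $X^\pm$. Over a square-zero thickening, the obstruction to lifting $x$ to the chain $X^\pm\to X'$ is a tangent vector to the local model of this chain, as in Lemma \ref{obs}. That local model maps isomorphically onto the local model of $X'$ \cite[Prop.~9.12]{RSZ2}. Since $x$ lifts to $X'$, the obstruction vanishes. This proves the claim.

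Hence $\lInt(x)=\Int(x,b)$ by \eqref{Int}, and (3) follows from Corollary \ref{pairs}.\qed

\begin{remark}
Let $g$ be a regular semi-simple element of the unitary group of $\BW$. Then $\Delta_g$ is regularly embedded, and its conormal bundle agrees with $\CC$ on $\Delta\cap\Delta_g$. By Serre's spectral sequence from the $\Tor$ of associated graded modules, formula \eqref{def} with $g$ in place of $x$ gives $\chi(\CO_\Delta\otimes^{\mathbb L}\CO_{\Delta_g})$. So the same formula defines the intersection numbers for the group and for the Lie algebra.
\end{remark}

\end{document}
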